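\documentclass{amsart}
\usepackage{amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}[theorem]{Result}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prelim}[theorem]{Preliminaries}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\ii}{\mathrm i}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{Choosing solutions of polynomial systems smoothly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the complex polynomial maps $F$ for which smooth solutions of
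$F(y(t))=a(t)$ survive all small smooth perturbations of $a$. The condition
is that the fibres be log canonical, and no derivatives are lost exactly
when they have rational singularities. This applies to curves of matrices.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F:X\to\C^p$ be a polynomial map on a Zariski open set
$X\subseteq\C^n$, and let $y$ be a smooth solution of
\begin{equation}\label{main}
F(y(t))=a(t)
\end{equation}
on a compact interval $I\subset\R$. If $a$ is changed slightly, is there
still a smooth solution near $y$? In other words, is the map
$F_*:C^\infty(I,X)\to C^\infty(I,\C^p)$, $y\mapsto F\circ y$, open? Systems
$P(c(t),y)=0$ with smooth coefficients $c(t)$ are included: take
$F(c,y)=(c,P(c,y))$.

For one equation in one unknown, Alekseevsky, Kriegl, Losik and Michor
\cite{AKLM} gave an algorithm for choosing smooth roots. It stops where
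roots have contact of infinite order, and there smoothness can really
fail. The best regularity that survives is Lipschitz for real roots
\cite{Br} and Sobolev of first order for complex ones \cite{PR}; for
continuous dependence in the Sobolev norms see \cite{PR2}. For systems, the
implicit function theorem answers our question if $y$ avoids the critical
points of $F$. Otherwise the linearized equation is not always solvable, so
the Nash--Moser theorem does not apply either. The approximation theorems
of \cite{To2}, \cite{vdP}, \cite{BBK} concern germs, and they exclude flat
coefficients or a flat Jacobian.

We give a complete answer, with no restriction on the way in which $y$
meets the critical points. It depends only on the singularities of the
fibres $X_a=F^{-1}(a)$.

The map $F_*$ is open if and only if $|F-a|^{-c}$ is locally integrable for
all $a\in\C^p$ and $0<c<2p$ (theorem \ref{A}). For normal fibres this says
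that they have codimension $p$ and \emph{log canonical singularities}. The
new solution is then $C^k$-close to the old one as soon as the perturbation
is small in $C^N$, for some $N$ depending on $k$.

Openness holds with $N=k$ for all $k$ if and only if the fibres have
codimension $p$ and \emph{rational singularities}. This is also equivalent
to the property that every smooth solution of \eqref{main} is a limit of
smooth solutions of the same equation which avoid the critical points
(theorem \ref{B}). As an application, every smooth curve of complex
matrices is a limit of smooth conjugates of its curve of companion
matrices.

Musta\c t\u a's description of these singularities by jets \cite{M1},
\cite{M2} gives the necessity quickly. The work lies in passing from jets
to smooth curves. We do this by induction on a stratification of the
critical set, and on the order of contact of $y$ with each stratum.

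\section{Choosing factors smoothly: three examples}

In this section $I=[-1,1]$ and $\ep>0$ is small.

\begin{example}[The square]
The solution $y=t$ of $y^2=t^2$ is unstable: no continuous solution of
$y^2=t^2+\ep$ is near it.
\end{example}

\begin{example}[Two factors]\label{two}
Let $F=y_1y_2$. The solutions $(t,t)$ and $(t,0)$ survive the addition of
$\ep$, since
\[
(t+\ii\sqrt\ep)(t-\ii\sqrt\ep)=t^2+\ep,\qquad
(t-\ii\delta)\cdot\frac{\ep}{t-\ii\delta}=\ep ,
\]
where $\delta=\ep^{1/(k+2)}$ gives closeness in $C^k$. In both cases a zero
leaves the real axis. This is the idea behind \ref{step}.

The second case also explains our setting. A function near $t$ must have a
zero if it is real valued, or if $t$ ranges over a disc in $\C=\R^2$. So
theorem \ref{A} fails for real solutions and for two parameters.

Derivatives are lost here. The function $t^{2k}=t^k\cdot t^k$ is a
$C^{2k-1}$-limit of functions which vanish near $0$, whereas a function
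$C^k$-close to $t^k$ has at most $k$ zeros. So one needs $N\ge2k$. For
continuous complex functions, openness of multiplication is due to Behrends
and to Kania and Ma\'slany, see \cite{KM}.
\end{example}

\begin{example}[Three factors]
Let $F=y_1y_2(y_1+y_2)$ and $y=(t,t)$. Then $F=2t^3+\ep t^2$ has no smooth
solution $C^1$-close to $y$. Indeed, at $t=0$ the three factors would have
nonzero derivatives, and none, one or all of them would vanish. Their
product cannot have order two.
\end{example}

\section{Choosing formal solutions}

\begin{prelim}\label{prel}
We put $d=n-p$, and we give $X_a$ its scheme structure. Let $\Sigma$ be the
closure in $\C^n$ of the set of critical points of $F$ in $X$. The letter
$K$ denotes a compact subset of $X$, which we may enlarge to a
semialgebraic one, and $K'$ a compact neighbourhood of $K$ in $X$. We write
$\|\cdot\|_k$ for the $C^k$-norm.

Let $J_kX=\{y\in(\C[t]/t^{k+1})^n:y(0)\in X\}$, and let $J_kF$ be the map
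induced by $F$. Its fibre over a constant $a$ is the jet scheme $J_kX_a$.
All components of its fibres have dimension at least $(k+1)d$, and by
Remmert's theorem $J_kF$ is open if and only if equality always holds. If
this is so for all $k$, then $F$ is called \emph{jet-flat}, following
Glazer and Hendel, see \cite{CGH}. It suffices to check the fibres
$J_kX_a$: replace $y(t)$ by $y(\lambda t)$, let $\lambda\to0$, and use the
semicontinuity of the fibre dimension.

We use the basic facts on semialgebraic sets from \cite{BCR}, in particular
the \L ojasiewicz inequality in the following form.
\begin{enumerate}
\item[(\L)] If $\delta\ge0$ is continuous and semialgebraic on a compact
semialgebraic set, and $f$ is semialgebraic and locally bounded on
$\{\delta>0\}$, then $|f|\le C\delta^{-A}$ for some $C$ and $A$.
\end{enumerate}
By \emph{interpolation} we mean the following inequality. If
$|f|\le\ep\le1$ and $|f^{(N)}|\le r^{-N}$ on an interval of length $r$, then
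$|f^{(i)}|\le C\ep^{1-i/N}r^{-i}$ for $i\le N$.
\end{prelim}

\begin{result}\label{mus}
\emph{(1) (\cite{M2}, \cite{DK})} One has $\dim J_kX_a\le(k+1)d$ for all
$k$ if and only if the pair $(X,p\cdot X_a)$ is log canonical, that is,
$|F-a|^{-c}$ is locally integrable for $0<c<2p$.

\emph{(2) (\cite{M1}, \cite{EM})} A local complete intersection variety has
rational singularities if and only if all its jet schemes are irreducible.
A normal one is log canonical if and only if all its jet schemes are
equidimensional.
\end{result}

Jet-flatness allows us to solve \eqref{main} to any finite order by a small
change of $y$. To reach infinite order we need the following fact.

\begin{proposition}\label{formal}
Let $F$ be jet-flat and $R=\C[[t]]$. For each $k\ge1$ there is $\nu$ with
this property: if $y\in R^n$, $y(0)\in X$ and $b\in t^\nu R^p$, then
$F(y+z)=F(y)+b$ for some $z\in t^kR^n$.
\end{proposition}

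\begin{proof}
Let $W$ be the set of pairs $x=(y,b)\in R^{n+p}$ with $y(0)\in X$ for which
there is no such $z$. Suppose that $\ord b=\min_j\ord b_j$ is unbounded on
$W$.

\emph{Step 1. There are $f_1,\dots,f_s\in\C[x]$ such that membership in $W$
is a Presburger condition on the numbers
$\ord f_i(x)\in\N\cup\{\infty\}$.}
By Pas's theorem \cite{Pas}, field quantifiers can be eliminated in
henselian valued fields of residue characteristic zero with an angular
component map. We have to remove the angular components. Let $x,x'$ be
tuples in an elementary extension of the valued field $\C((t))$ such that
the orders of all $f(x)$ and of all $f(x')$, $f\in\C[x]$, satisfy the same
Presburger conditions. Then $\C(x)\cong\C(x')$ as valued fields. The
multiplicative group of an algebraically closed field is divisible. Hence
$\C(x)$ has an angular component map with values in the algebraic closure
of its residue field, and both this map and its transport to $\C(x')$
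extend to the whole field. For these two structures Pas's theorem shows
that $x$ and $x'$ satisfy the same formulas, in particular the one defining
$W$. The compactness theorem of logic gives the assertion.

\emph{Step 2. There is $x(\sigma)\in\C[\sigma][[t]]^{n+p}$ with
$x(0)=(y_0,0)$, $y_0(0)\in X$, and $x(\ep t^M)\in W$ for all
$\ep\in\C\setminus\{0\}$ and $M\in\N$.}
This is a form of curve selection; compare \cite{No}. Include the $b_j$
among the $f_i$. Let $V\subseteq\C^{n+p}$ be a minimal algebraic set such
that $\ord b$ is unbounded on $W\cap V(R)$; it is irreducible. Take a
resolution $\tilde V\to V$ and a divisor $\sum E_l$ with simple normal
crossings which contains the exceptional set and the zeros of those $f_i$
that do not vanish on $V$. By minimality we may restrict attention to arcs
which lift to $\tilde V$ and lie in no $E_l$.

For such an arc the finite $\ord f_i$ are linear forms, with coefficients
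in $\N$, in the vector of its orders along the $E_l$. So this vector
decides membership in $W$, and the vectors coming from $W$ form a
Presburger set. Such a set is a finite union of sets
$\alpha+\N\beta^1+\dots+\N\beta^r$ with nonnegative vectors \cite{GS}. On
one of them $\ord b$ is unbounded. Put $\beta=\sum\beta^j$ and replace
$\alpha$ by $\alpha+\beta$. Near the origin of an arc with vector $\alpha$
choose coordinates $w$ such that $E_l=\{w_l=0\}$ when $\alpha_l>0$. Put
$w_l=t^{\alpha_l}\sigma^{\beta_l}$ for these $l$, and keep the other
coordinates constant. The image in $V$ is $x(\sigma)$. Each $b_j$ is
divisible by some $w_l$ with $\beta_l>0$, so $b$ vanishes for $\sigma=0$.

\emph{Step 3.} For $N\ge k$ let $S_N$ be the set of solutions of
$F(y)\equiv F(y_0)\bmod t^N$ in the affine space $(y_0+t^kR^n)/t^N$. Let
$c_N$ be its codimension at $y_0$. Since $S_{N+1}$ is cut out of
$S_N\times\C^n$ by $p$ equations, $c_{N+1}\le c_N+p$. Jet-flatness gives
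$\dim S_N\le Nd$, so $c_N\ge Np-kn$. Hence $c_N-Np$ is constant from some
$M\ge k$ on. For $N>M$ the map
\[
S_M\times\C^{(N-M)n}\to t^MR^p/t^NR^p,\qquad y\mapsto F(y)-F(y_0),
\]
therefore has at $y_0$ a fibre whose codimension is the dimension of the
target. So its image is a neighbourhood of $0$.

Write $x(\ep t^M)=(y_\ep,b_\ep)$ and $a_\ep=F(y_\ep)+b_\ep$. Then
$a_\ep\equiv F(y_0)\bmod t^M$, and the coefficients of $a_\ep$ are
polynomials in $\ep$. The set of $\ep$ for which
$F(y)\equiv a_\ep\bmod t^N$ is solvable in $y_0+t^kR^n$ is constructible
and contains a neighbourhood of $0$, so its complement is finite. Some
$\ep\ne0$ works for all $N$. By Greenberg's theorem \cite{Gr}, a system
over $R$ which is solvable modulo each $t^N$ is solvable. Thus $F(y)=a_\ep$
for some $y\in y_0+t^kR^n=y_\ep+t^kR^n$, contrary to $x(\ep t^M)\in W$.
\end{proof}

\section{Choosing local solutions at points of finite contact}

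\begin{definition}\label{stable}
A \emph{gauge} is one of the following functions along a curve $y$:
\[
\omega_Z(y)=\dist(y,Z),\qquad
\omega_{g,m}(y)=\max_{0\le i\le m}|(g\circ y)^{(i)}|.
\]
Here $Z\subset\C^n$ is algebraic, $g$ is a complex polynomial, and
$\omega_\emptyset=1$. A \emph{correction} for a smooth curve $y$ and a
smooth \emph{error} $e$ is a smooth $z$ such that $y+z$ lies in $X$ and
\[
F(y+z)=F(y)+e.
\]
We call $F$ \emph{$\omega$-stable} if for all $K$ and $k$ there is $N$ with
the following property. Let $0<h\le\frac12$, and let $y$ be a curve in $K$
defined on a compact interval containing the closed $h$-neighbourhood $V$
of $\supp e$. Suppose that on $V$
\[
|y^{(i)}|\le h^{-i}\quad(1\le i\le N),\qquad \omega(y)\ge h,\qquad
\|e\|_N\le h^N.
\]
Then there is a correction $z$ with support in $V$ and $\|z\|_k\le h^k$.
\end{definition}

Our aim is to prove that jet-flat maps are $1$-stable.

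\begin{lemma}[Localization]\label{loc}
For $\omega$-stability it suffices that for all $K$ and $k$ there is $N$
with the following property. If $0<h\le\frac12$, $0<\ell\le h^N$,
$y:[-3\ell,3\ell]\to K$, and
\begin{equation}\label{L}
|y^{(i)}|\le2\quad(1\le i\le N),\quad \omega(y)\ge h,\quad
\supp e\subseteq[-\ell,\ell],\quad \|e\|_N\le\ell^N,
\end{equation}
then there is a correction with support in $(-3\ell,3\ell)$ and
$\|z\|_k\le\ell$.
\end{lemma}

\begin{proof}
In the situation of \ref{stable} substitute $ht$ for $t$. Then
$|y^{(i)}|\le1$ and $\omega(y)\ge h^{m+1}$ on the $1$-neighbourhood of
$\supp e$, where $m=0$ for $\omega_Z$. Put $k_6=k+m$. For $j=6,\dots,1$ let
$k_{j-1}\ge k_j$ be a number $N$ which belongs to $K'$ and $k_j$ in the
hypothesis. Let $\ell=h^L$ with $L$ large. A partition of unity gives
$e=\sum e_i$ with $\supp e_i\subseteq[(i-1)\ell,(i+1)\ell]$, and
$\|e_i\|_{k_0}\le\ell^{k_0}$ if $N$ is large.

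We correct in six rounds. In round $j=1,\dots,6$ we treat all nonzero $e_i$
with $i\equiv j\bmod6$, using the order $k_j$. These corrections have
disjoint supports. The earlier rounds have changed $y$ by at most $5\ell$
in $C^{k_{j-1}}$, so \eqref{L} holds with $K'$ and $h^{m+2}$. In the
original variable the total correction has
$\|z\|_k\le6\ell h^{-k}\le h^k$.
\end{proof}

When we verify \ref{loc}, the number $N$ is always chosen last. The
constants $c,C,A$ do not depend on $N,h,\ell,y,e$, and $C_h$ denotes a
bound of the form $h^{-A}$. The symbol $o(1)$ refers to $N\to\infty$. Thus
$C_h\ell^\theta=o(1)$ for each fixed $\theta>0$.

\begin{lemma}\label{reg}
Every $F$ is $\omega_\Sigma$-stable.
\end{lemma}

\begin{proof}
Assume \eqref{L}. By (\L) some $p\times p$ minor of $dF$ at $y(0)$ has
modulus at least $1/C_h$. So $F$ and $d$ of the coordinates form a
holomorphic chart which, like its inverse, is defined on a ball of radius
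$1/C_h$. Add $e$ to the first $p$ coordinates and use Cauchy's estimates.
\end{proof}

\begin{lemma}\label{dyadic}
Let $F$ be $\omega$-stable. For all $K$ and $k$ there is $\mu$ with the
following property. Let $\tau\in\C$ and let $r(t)=|t-\tau|\le1/\mu$ on a
compact interval $J$. Let $y:J\to K$ and $e$ satisfy
\[
|y^{(i)}|\le3\quad(1\le i\le\mu),\qquad\omega(y)\ge r^2,\qquad
|e^{(i)}|\le r^\mu\quad(i\le\mu).
\]
Suppose that $e$ vanishes within distance $\max r^2$ of the ends of $J$,
and that $e$ is flat at $\tau$ if $\tau\in J$. Then there is a correction
$z$ with support in the interior of $J$ and $|z^{(i)}|\le r^k$ for
$i\le k$. It is flat at $\tau$ if $\tau\in J$.
\end{lemma}

\begin{proof}
A dyadic partition of unity gives $e=\sum e_j$, where $e_j$ is supported in
$2^{-j-1}\le r\le2^{-j+1}$ and $\|e_j\|_i\le C_i2^{ji-(j-1)\mu}$ for
$i\le\mu$. Only large $j$ occur. Apply \ref{stable} to $e_j$ with
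$h_j=8^{-j}$, in three rounds according to $j\bmod3$. The orders decrease
from round to round as in \ref{loc}, the last one being $k+m+2$. Within one
round the supports are disjoint. Near $\supp e_j$ we have
$\omega(y)\ge2h_j$, and earlier rounds change this gauge by $O(h_j^2)$. So
for large $\mu$ all hypotheses hold, and we get $z$ on $J\setminus\{\tau\}$
with the stated bounds.

Let $\tau\in J$. At the start of a round the curve is smooth, and
$\|e_j\|_N=o(h_j^N)$ as $j\to\infty$, for each $N$. So in \ref{stable} we
may let the order tend to infinity with $j$. The sum of the corrections of
this round is then smooth and flat at $\tau$.
\end{proof}

The algorithm of \cite{AKLM} first finds the centre of a cluster of roots.
In the next proof we look for the centre of a cluster of zeros of
$g\circ y$, and solve the equation to high order there. The difficulty is
that the centre moves when $y$ is corrected. We therefore allow complex
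times, by means of almost analytic extensions.

\begin{proposition}\label{step}
Let $F$ be jet-flat and $m\ge1$. If $F$ is $\omega_{g,m-1}$-stable, then it
is $\omega_{g,m}$-stable.
\end{proposition}

\begin{proof}
We verify \ref{loc}, and may assume $k\ge m+3$. Take $\mu\ge k$ from
\ref{dyadic} for $K'$, $k$ and $\omega_{g,m-1}$. Take $\nu\ge2\mu+2$ from
\ref{formal}, with $2\mu+2$ in place of $k$. Put $a=F(y)+e$.

\emph{Step 1. Choice of scales.}
By jet-flatness each point of $J_\nu X$ has a neighbourhood on which
$\Pi=(J_\nu F,\pi)$, with a suitable linear map $\pi$, is a branched
covering of an open set in $\C^{(\nu+1)n}$. The $\nu$-jets of $y$ lie in a
fixed compact set. So finitely many such coverings suffice, each used on a
compact part of its domain. Their fibres depend H\"older continuously on
the base point. Fix an integer $D$ which bounds their degrees and satisfies
\begin{equation}\label{holder}
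\dist(\eta,\Pi^{-1}(v))\le C|\Pi(\eta)-v|^{1/D}.
\end{equation}
Put $\rho_0=\ell^{2\nu+2}$, $\rho_{i+1}=\rho_i^{D+2}$ and
$\ep=\rho_{D+1}$.

If $\omega_{g,m-1}(y)\ge\ep$ on $[-2\ell,2\ell]$, we apply the hypothesis
with $\ep$ in place of $h$. Otherwise we move the origin to a point of this
interval where $\omega_{g,m-1}(y)<\ep$. Then $c_0=(g\circ y)^{(m)}(0)$
satisfies $|c_0|\ge h$. Let $\eta_0$ be the $\nu$-jet of $y$ at $0$. Choose
$\rho\in\{\rho_0,\dots,\rho_{D-1}\}$ such that no point of
$\Pi^{-1}(\Pi(\eta_0))$ has its distance from $\eta_0$ in
$(\rho^{D+2},\rho]$. Put $\delta=\rho^{D+1}$.

\emph{Step 2. Choice of a complex time.}
Let $L$ be a large constant depending on $D$, and let $\tau\in\C$ with
$|\tau|\le L\delta$. For a smooth $f$ let $j_\tau f$ be the $\nu$-jet at
$\tau$ of the Taylor polynomial of degree $N_1$ of $f$ at
$\operatorname{Re}\tau$. Define $j^0_\tau f$ likewise from the Taylor
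polynomial at $0$. Since $\ep$ is a fixed power of $\ell$, we can fix
$N_1>\nu$ such that $|j_\tau a-j^0_\tau a|\le\ep$. Put
\[
v(\tau)=(j_\tau a,\pi(\eta_0)+\zeta),\qquad
v^0(\tau)=(j^0_\tau a,\pi(\eta_0)+\zeta),
\]
where $\zeta$ is any vector with $|\zeta|\le\ep$. Its choice will matter
only in \ref{B}. The map $v$ is continuous, and $v^0$ is holomorphic. Their
values lie in a ball $V$ of radius $C\delta$ about $\Pi(\eta_0)$. Since
$\delta^{1/D}=o(\rho)$, the choice of $\rho$ and \eqref{holder} show that
$\Pi^{-1}(V)\cap B(\eta_0,\rho/2)$ is a branched covering of $V$. We call
its points \emph{sheets} and count them with multiplicity. Put
\[
T(\tau,\eta)=\tau-c_0^{-1}(g\circ\eta)^{(m-1)}(0).
\]
This function is $C/h$-Lipschitz in $\eta$, and $\rho^{D+2}/h=o(\delta)$.
So by \eqref{holder} we have $T(0,\eta)=o(\delta)$ for all sheets $\eta$
over $v^0(0)$. For the same reason each value of $T(\tau,\cdot)$ on the
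sheets over $v(\tau)$ is within $o(\delta)$ of a value on the sheets over
$v^0(\tau)$, and conversely.

\emph{Claim. There are $\tau$ and a sheet $\eta$ over $v(\tau)$ such that
$T=\tau$ or $|T-\ii\delta|\le\delta/2$.}

Suppose that the second case never occurs. Then $|T-\ii\delta|\ge\delta/3$
on the sheets over $v^0(\tau)$, so $f=T/(T-\ii\delta)$ satisfies $|f|\le4$
there. The elementary symmetric functions of these values of $f$ are
holomorphic in $|\tau|<L\delta$, bounded by $5^D$, and $o(1)$ at $\tau=0$.
By the Schwarz lemma they are at most $2\cdot5^D/L+o(1)$ for
$|\tau|\le\delta$. If $L$ is large, this gives $|f|\le\frac14$ and hence
$|T|\le\delta/3$. Therefore $|T|<\delta$ on all sheets over $v(\tau)$ for
$|\tau|\le\delta$. The continuous function
$\prod_\eta(\tau-T(\tau,\eta))$, taken over these sheets, then has positive
winding number on $|\tau|=\delta$. So it has a zero, and the claim follows.

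Fix such $\tau$ and $\eta$, and put $r(t)=|t-\tau|$. In both cases of the
claim
\begin{equation}\label{compare}
r(t)\le(2L+5)|t-T|\qquad\text{for all }t\in\R.
\end{equation}

\emph{Step 3. Solving to order $\nu$ at $\tau$.}
Let $P$ be the polynomial of degree at most $\nu$ whose jet at $\tau$ is
$\eta-j_\tau y$. Its coefficients are $O(\rho)$. Let $\chi$ be a cutoff
function at scale $\ell$, equal to $1$ for $|t|\le\ell/4$ and to $0$ for
$|t|\ge\ell/2$. Put $y_1=y+\chi P$, so that
$\|y_1-y\|_{\nu+1}\le C\ell^{\nu+1}$.

Let $\hat y$ and $\hat a$ be the Taylor polynomials of degree $N_1$ of
$y_1$ and $a$ at $\xi=\operatorname{Re}\tau$. The jet of $\hat y$ at $\tau$
is $\eta$, so $\hat a-F(\hat y)$ is divisible by $(t-\tau)^{\nu+1}$. Since
$|t-\xi|\le r(t)$, Taylor's formula gives
\[
|(a-F(y_1))^{(i)}|\le Cr^{\nu+1-i}\qquad(i\le\nu).
\]
In the same way, since $c_0^{-1}(g\circ\eta)^{(m)}(0)=1+O(\rho/h)$,
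\[
c_0^{-1}(g\circ y_1)^{(m-1)}(t)=t-T+O\bigl((\rho+r)r/h\bigr).
\]
With \eqref{compare} we obtain
$|(g\circ y_1)^{(m-1)}|\ge chr\ge2r^2$ on the whole interval.

\emph{Step 4. Removing the remaining error.}
If $\tau\notin\R$, put $y_2=y_1$. If $\tau\in\R$, then \ref{formal} and
Borel's lemma give a smooth $w=O(r^{2\mu+2})$ such that $a-F(y_1+w)$ is
flat at $\tau$. After cutting $w$ off close to $\tau$ we have
$|w^{(i)}|\le r^{2\mu+1-i}$ for $i\le\mu$, and we put $y_2=y_1+w$. In both
cases \ref{dyadic} applies to $y_2$ and the error $a-F(y_2)$. It yields a
solution $\tilde y$ of $F(\tilde y)=a$ which equals $y$ near the ends and
satisfies $\|\tilde y-y\|_k\le\ell$. For later use we note that
\begin{equation}\label{after}
(g\circ\tilde y)^{(m-1)}(t)\ne0\text{ for }t\ne\tau,\qquad
\tilde y(\tau)=\eta(0)\text{ if }\tau\in\R.
\end{equation}
\end{proof}

The \emph{order of contact} of $y$ with $Z$ at $t$ is the least order at
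$t$ of the functions $g\circ y$, where $g$ is a polynomial vanishing on $Z$.

\begin{corollary}\label{finite}
Let $F$ be jet-flat and $\omega_Z$-stable, and fix $K,k,M$. Then for large
$N$ the conclusion of \ref{loc} holds for all $y,e$ as there, for any
gauge, with $\sup\dist(y,Z)\ge\ell^M$. These curves have everywhere finite
order of contact with $Z$.
\end{corollary}

\begin{proof}
Fix generators $g$ of the ideal of $Z$. Since $|g|\le C\dist(\cdot,Z)$ on
compact sets, $F$ is $\omega_{g,0}$-stable, and by \ref{step} it is
$\omega_{g,m}$-stable for all $m$. By (\L) there is a fixed $m$ such that
$\sup|g\circ y|\ge\ell^m$ for some generator. Taylor's formula at any point
$t$ gives $\ell^m\le2\omega_{g,m}(y)(t)+C\ell^{m+1}$. So
$\omega_{g,m}(y)\ge\ell^{m+1}$, and we apply \ref{stable} with $\ell^{m+1}$
in place of $h$.
\end{proof}

\section{Choosing local solutions at points of infinite contact}

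It remains to treat curves which stay extremely close to a stratum of the
critical set. Such a curve may oscillate infinitely often. We shall discard
it near the support of the error, build a new solution there, and join the
two on intervals where the old curve is under control. These intervals come
from the scale function which Fefferman and Phong \cite{FP} and Bony
\cite{Bo} used for sums of squares.

\begin{lemma}[Scales]\label{scale}
Let $v$ be smooth and vector valued on $[-3\ell,3\ell]$, with
$|v^{(i)}|\le\ell^{M-i}$ for $i\le M$. Let $J$ be a subinterval of length
$\ell$. Then there are $t_*$ in the middle third of $J$, a number
$0<r\le\ell$, and an interval $J^*\subseteq[t_*-r/6,t_*+r/6]$ of length
$cr$ such that
\[
|v^{(i)}(t)|\le C(r+|t-t_*|)^{M-i}\qquad(i\le M,\ |t|\le3\ell)
\]
and one of the following holds:
\begin{enumerate}
\item[(a)] One component of $v$ has modulus at least $cr^M$ on $J^*$.
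\item[(b)] $r=\ell$ and $v=0$ on $J^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ vanishes on the middle third, we have (b). Otherwise choose $t_*$
there with $v(t_*)\ne0$, and put $r=\max_{i<M}|v^{(i)}(t_*)|^{1/(M-i)}$.
The upper bounds follow from Taylor's formula. The function
$r^{-M}v(t_*+rs)$ is bounded in $C^M$ for $|s|\le\frac16$, and one of its
derivatives of order less than $M$ has norm $1$ at $0$. By interpolation
its supremum is bounded below, and (a) follows.
\end{proof}

We shall apply this on two or three of the intervals $[-3\ell,-2\ell]$,
$[\ell,2\ell]$, $[2\ell,3\ell]$. To the resulting $t_j,r_j,J^*_j$ we attach
the \emph{weight}
\[
\rho(t)=\Bigl(\sum_j\bigl(r_j^2+(t-t_j)^2\bigr)^{-1/2}\Bigr)^{-1}.
\]
It satisfies $|\rho^{(i)}|\le C_i\rho^{1-i}$ and is comparable to
$\min_j(r_j+|t-t_j|)$. So it is comparable to $r_j$ on $J^*_j$ and to
$\ell$ on $[-\ell,\ell]$.

\begin{proposition}[The product]\label{product}
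The map $F=y_1y_2$ on $\C^2$ is $1$-stable.
\end{proposition}

\begin{proof}
It is jet-flat by \ref{mus} and $\omega_{\{0\}}$-stable by \ref{reg}. We
verify \ref{loc}. Put $M=k+2$. By \ref{finite} we may assume
$|y|\le\ell^{M+1}$, hence $|y^{(i)}|\le C\ell^{M+1-i}$ for $i\le2M$. Apply
\ref{scale} to $y$ on the two outer intervals, and to $y_1y_2$ with
exponent $2M$ on $[\ell,2\ell]$. Then $a=y_1y_2+e$ satisfies
$|a^{(i)}|\le C\rho^{2M-i}$ for $i\le M$. So the two solutions
\[
Y^1=(\rho^M,a\rho^{-M}),\qquad Y^2=(a\rho^{-M},\rho^M)
\]
have $i$-th derivatives $O(\rho^{M-i})$ for $i\le M$, and so has $y$.

Let $u,w$ be two solutions on some $J^*$ with these bounds. Suppose that
$|u_1|,|w_1|\ge cr^M$. Then $w_1/u_1=\exp\lambda$ with
$|\lambda^{(i)}|\le Cr^{-i}$. If $\chi$ is a smooth step on $J^*$, the
solution $(u_1\exp(\chi\lambda),u_2\exp(-\chi\lambda))$ leads from $u$ to
$w$ with bounds of the same kind. The same works for the second components.
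In case (b) we have $a=0$ on $J^*$, and we pass from $u$ through $0$ to $w$
by multiplying with cutoff functions.

So on each outer interval we can join $y$ to one of $Y^1,Y^2$. On the third
interval we can join $Y^1$ and $Y^2$, if this is needed. The resulting
correction has $\|z\|_k\le C\ell^2\le\ell$.
\end{proof}

For the rest of this section $F$ is jet-flat. We call an algebraic set
$Z\subseteq\Sigma$ \emph{thin} if $Z\cap X_a$ has codimension at least $2$
in $X_a$ for every $a$.

\begin{proposition}\label{nodes}
Regular points of $F$ are dense in each fibre, and $F$ is
$\omega_Z$-stable for some thin $Z$.
\end{proposition}

\begin{proof}
Over a point where $dF$ has corank $j$, the fibre of $J_1X_a$ has dimension
$d+j$. So these points have codimension at least $j$ in $X_a$, which gives
the first assertion.

Call a critical point a \emph{node} if $dF$ has corank $1$ and the Hessian,
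as a quadratic form on $\ker dF$ with values in the cokernel, has rank at
least $2$. Near a node the Morse lemma with parameters gives coordinates
$(x,w_1,w_2)$ in which, after a unitary change of $\C^p$,
\begin{equation}\label{morse}
F=(x_1,\dots,x_{p-1},\,w_1w_2+\beta(x)).
\end{equation}
Hence the other critical points form a closed algebraic subset of $X$. Let
$Z$ be its closure in $\C^n$.

Suppose that $Z\cap X_a$ has a component $S$ of dimension $d-1$. Near a
general point of $S$ the fibre is a hypersurface $f=0$ in $\C^{d+1}$,
singular along $S=\{w_1=w_2=0\}$, with Hessian of constant rank at most
$1$. So we may assume $f\in(w_1^2)+(w_1,w_2)^3$. All $5$-jets with
$\ord w_1\ge3$ and $\ord w_2\ge2$ then lie in $J_5X_a$. They form a set of
dimension $6d+1$, which is impossible. Thus $Z$ is thin.

At a node in $K'$ with distance at least $h/2$ from $Z$, the chart
\eqref{morse} and its inverse exist on balls of radius $1/C_h$. Indeed, by
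(\L) the relevant singular values of $dF$ and of the Hessian are at least
$1/C_h$. As in \ref{reg} take $F_1,\dots,F_{p-1}$ among the coordinates
$x$, and normalize the quadratic part of $F_p$ in $w$. After scaling $w$ by
$\ep$ and $x$ by $\ep^2$, the function $\ep^{-2}(F_p(x,w)-F_p(x,0))$ is
within $C_h\ep$ of $w_1w_2$ on the unit polydisc. Once this is small, the
Morse lemma holds with uniform bounds.

Now assume \eqref{L}. Either $y$ lies well inside such a chart, or
$\dist(y,\Sigma)\ge1/C_h$ and \ref{reg} applies. In the chart, add
$e_1,\dots,e_{p-1}$ to $x_1,\dots,x_{p-1}$. This leaves an error for the
product $w_1w_2$, supported in $[-\ell,\ell]$ and of size $C_h\ell^N$ in
any fixed norm. We correct it by \ref{product}, with $\ell$ in place of $h$
and $k+2$ in place of $k$.
\end{proof}

\begin{lemma}\label{paths}
Let $Z$ be thin. For each $K$ there are $A\ge1$ and $\ep_0>0$ such that the
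following holds for $y,y'\in K$ and $0<\delta\le\ep\le\ep_0$.
\begin{enumerate}
\item If $|a-F(y)|\le\ep^A$, then $X_a$ meets $B(y,\ep)$.
\item If $y,y'\in X_a$ and $|y-y'|\le\ep^A$, then $y$ and $y'$ are joined
by a path in $X_a\cap B(y,\ep)$.
\item If in addition $y$ and $y'$ have distance at least $\delta$ from $Z$,
the path can be kept at distance at least $\delta^A$ from $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2) it suffices to find, near each point, some positive radius
in place of $\ep^A$. Compactness then gives a uniform radius, and the best
one is a semialgebraic function of $\ep$. So (1) holds because $F$ is open.

(2) Fix $y$, say with $F(y)=0$. Choose an arbitrarily small branched
covering $\Pi=(F,\pi):U\to B_1\times B_2$ of a product of balls, of degree
$D$, with $\Pi^{-1}(0)=\{y\}$. We show that $X_a\cap U$ is connected for
small $a$. We may assume that $\Pi_*\mathcal O_U$ is free with a bounded
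basis $f_1,\dots,f_D$. Since regular points are dense in $X_0$, the
discriminant $\det\Tr(f_if_j)$ has no zero on some circle about $0$ in a
complex line of $\{0\}\times B_2$. (If $d=0$, then $D=1$.)

Suppose that $X_a\cap U$ is disconnected for a sequence $a\to0$. Write the
characteristic function of one component as $\chi_a=\sum c_{a,j}f_j$, with
$c_{a,j}$ holomorphic on $B_2$. The traces $\Tr(\chi_af_i)$ are uniformly
bounded. By Cramer's rule and the maximum principle the $c_{a,j}(0)$ are
bounded. A limit of them defines an idempotent in the local algebra
$\mathcal O_{U,y}/(\Pi)$ with trace between $1$ and $D-1$. This is
impossible.

(3) A connected local complete intersection stays connected when an
analytic subset of codimension at least $2$ is removed \cite{Ha}. So there
is a path as in (2) which avoids $Z$. Let $1/f(y,y',\ep)$ be the supremum
of the distances from $Z$ of such paths. The function $f$ is semialgebraic.
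It is also locally bounded: take finely spaced points on one path, move
them into a neighbouring fibre by (1), and join them there by (2), both
used on $K'$. Now apply (\L) with $\min(\ep,\dist(y,Z),\dist(y',Z))$.
\end{proof}

To turn these paths into curves with bounded derivatives we use two facts
about semialgebraic data of bounded complexity.
\begin{enumerate}
\item[(Y1)] A bounded semialgebraic function on an interval of length $c$
is bounded in $C^N$ on a subinterval of length $c'$. This follows from
piecewise monotonicity of its derivatives and the mean value theorem.
\item[(Y2)] A compact semialgebraic subset of a fixed cube in $\R^{1+m}$ is
the union of the images of boundedly many semialgebraic maps on
$[0,1]^{1+m}$, of bounded complexity and bounded $C^N$-norm, whose first
component depends only on the first variable. This is the cellular form of
the Yomdin--Gromov lemma \cite{BN}; see also \cite{Bu}.
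\end{enumerate}

\begin{lemma}[Joining]\label{join}
Let $Z$ be thin and let $F$ be $\omega_Z$-stable. For all $K$ and $k$ there
is $\kappa$, and then for each $M$ there are $N$ and $r_0>0$, with the
following property. Let $J$ have length $r\le r_0$, and let
$y_0,y_1:J\to K$ be smooth with $F(y_0)=F(y_1)$ and
\[
|y_0-y_1|\le r^\kappa,\qquad\dist(y_j,Z)\ge r^M,\qquad
|y_j^{(i)}|\le r^{-i/2}\quad(1\le i\le N).
\]
Then there is a smooth $y:J\to X\setminus Z$ with $F(y)=F(y_0)$ and
$\|y-y_0\|_k\le r^k$, equal to $y_0$ near the left end and to $y_1$ near
the right end.
\end{lemma}

\begin{proof}
Take $A$ from \ref{paths} for $K'$. Put $\kappa=(4k+2)A+1$,
$\theta=1/(3A)$, $\ep=r^{4k+2}$ and $\delta=r^{M+1}$, where we may assume
$M\ge\kappa$. We choose $N$ large and then $r_0$ small; in this proof the
constants may depend on $N$. Let $p_j$ be a Taylor polynomial of $y_j$ of
degree $N-1$, so that $|(y_j-p_j)^{(i)}|\le r^{N/2-i}$. Put
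\[
E_t=\{x:|x-p_0(t)|\le\ep,\ \dist(x,Z)\ge\delta^A,\
|F(x)-F(p_0(t))|\le Cr^{\theta N}\}.
\]
By \ref{paths}(1) a segment of length at most $r^{\theta N}$ leads from
$p_1(t)$ into the fibre of $p_0(t)$, and by \ref{paths}(3) we can continue
in this fibre to $p_0(t)$. So $p_0(t)$ and $p_1(t)$ lie in one component of
$E_t$.

Rescale $J$ to $[0,1]$ for the moment, and apply (Y2) to
$\{(t,x):x\in E_t\}$. By (Y1) we can invert the first components of the
charts on a subinterval $J'\subset(\frac14,\frac34)$ of length $c$. Thus
for $t\in J'$ we have $E_t=\bigcup_\alpha\psi_\alpha(t,[0,1]^{2n})$, with
$\psi_\alpha$ bounded in $C^N$. These pieces are compact, so $p_0(t)$ and
$p_1(t)$ are linked by a chain of distinct ones:
\[
p_0(t)=\psi_{\alpha_1}(t,s_1),\qquad
\psi_{\alpha_i}(t,s_i')=\psi_{\alpha_{i+1}}(t,s_{i+1}),\qquad
\psi_{\alpha_l}(t,s_l')=p_1(t).
\]
By semialgebraic choice and (Y1) we may shrink $J'$ by a bounded factor so
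that the $\alpha_i$ are constant and the $s_i(t),s_i'(t)$ are bounded in
$C^N$. Divide $J'$ into $l$ equal parts. On the $i$-th part put
$w=\psi_{\alpha_i}(t,(1-\chi_i)s_i+\chi_is_i')$ with a smooth step
$\chi_i$. Put $w=p_0$ to the left of $J'$ and $w=p_1$ to the right. Then
$w(t)\in E_t$, and in the original variable $|w^{(i)}|\le Cr^{-i}$ for
$i\le N$.

With a smooth step $\chi$ in the middle half of $J$ put
\[
\tilde y=w+(1-\chi)(y_0-p_0)+\chi(y_1-p_1).
\]
An arbitrarily $C^N$-small change in the middle half makes $\tilde y$
smooth. The error $e=F(y_0)-F(\tilde y)$ is supported there, and we have
$|e|\le Cr^{\theta N}$ and $|\tilde y-y_0|\le2\ep$. Interpolation gives
\[
\|\tilde y-y_0\|_k\le Cr^{k+1},\qquad
|e^{(i)}|\le Cr^{\theta N/2-i}\quad(i\le N/2).
\]
Moreover $\dist(\tilde y,Z)\ge h:=\delta^A/2$, and $h$ does not depend on
$N$. So for large $N$ the $\omega_Z$-stability gives a correction with
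$\|z\|_k\le h^{k+2}$. Put $y=\tilde y+z$.
\end{proof}

The new solution near the support of the error will come from the next
lemma, a version with parameters of Tougeron's implicit function theorem
\cite{To1}.

\begin{lemma}\label{section}
Let $Y\subseteq\Sigma$ be irreducible and meet $X$. There are a linear map
$\lambda:\C^n\to\C^{\dim Y}$, an algebraic set $Y'\subsetneq Y$, an integer
$q\ge1$, and for each $K$ an exponent $A$, with the following property. Let
$0<h\le\frac12$, and let $u_0\in Y\cap K$ have distance at least $h$ from
$Y'$. Then there is a holomorphic map $\Gamma(x,s,b)$ into $B(u_0,1)$,
defined for $|x-\lambda u_0|<h^A$, $|s|<h^A$ and $b\in\C^p$, $|b|<1$, such
that:
\begin{enumerate}
\item $\Gamma(x,0,b)=u(x)$ is the local inverse of $\lambda|Y$ through
$u_0$, and $|y-u(\lambda y)|\le h^{-A}\dist(y,Y)$ for $|y-u_0|<h^A$.
\item $F(\Gamma(x,s,b))=F(u(x))+s^qb$.
\item $\dist(\Gamma(x,s,b),\Sigma)\ge|s|^q$.
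\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ be a Noether normalization of $Y$ of norm at most $1$. Let
$L$ be the algebraic closure of the function field of $Y$, and $u\in L^n$
the generic point. By \ref{nodes}, regular points are dense in the fibre
through $u$, also over $L$. So there is $\gamma\in L[[s]]^n$ with
$\gamma(0)=u$ and $F(\gamma)=F(u)$, along which some $p\times p$ submatrix
$H$ of $dF$ has a determinant of finite order $l$. Say that $H$ belongs to
the first $p$ variables. Put $q=2l+1$, and let $P$ be the truncation of
$\gamma$ modulo $s^q$. Then
\[
F(P)=F(u)+s^qS(s),\qquad \det H(P)=s^l\phi(s),\qquad\phi(0)\ne0.
\]
We look for $\Gamma=P+s^{l+1}(w,0)$ with $w\in\C^p$. We have
$F(\Gamma)=F(P)+s^{l+1}H(P)w+s^{2l+2}Q(s,w)$ with a polynomial $Q$. If
$H^*$ is the adjugate of $H(P)$, then (2) follows from
\begin{equation}\label{toug}
\phi(s)w+sH^*Q(s,w)=H^*(b-S(s)).
\end{equation}

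The coefficients of $P$ and $1/\phi(0)$ are finitely many algebraic
functions of $x=\lambda u$. Choose a polynomial $\Delta(x)\ne0$ such that
$Y$ is unramified over $\{\Delta\ne0\}$ and these functions are regular on
a finite unramified covering of that part of $Y$. Put
$Y'=Y\cap\{\Delta\circ\lambda=0\}$. By (\L) these functions have, together
with $u$, holomorphic branches bounded by $C_h$ on a ball of radius $1/C_h$
about $\lambda u_0$. Also the other branches of $Y$ stay at distance
$1/C_h$ from $u_0$. This gives (1). For $|s|<h^A$ with large $A$, the
contraction principle solves \eqref{toug} with $w$ holomorphic and
$|w|\le C_h$. Then $|\det H(\Gamma)|\ge|s|^l/C_h$. Since $\det H$ vanishes
on $\Sigma$ and $q>l$, we get (3) after increasing $A$.
\end{proof}

\begin{proposition}\label{descent}
Let $Z$ be thin and meet $X$, and let $F$ be $\omega_Z$-stable. Then $F$ is
$\omega_{Z'}$-stable for some algebraic set $Z'\subsetneq Z$.
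\end{proposition}

\begin{proof}
Apply \ref{section} to a component $Y$ of $Z$ which meets $X$. Let $Z'$ be
the union of $Y'$ and the other components. We verify \ref{loc} for
$\omega_{Z'}$, with $k\ge1$. Take an integer $\kappa\ge k+1$ from
\ref{join} for $K'$ and $k$. Put $M=4\kappa q+1$, and let $N_1>M$ be a
number which \ref{join} attaches to $M$. Only derivatives of order at most
$N_1$ will be estimated.

By \ref{finite} we may assume $\dist(y,Z)\le\ell^{M+2}$. Take $\Gamma$ and
$u$ at a point of $Y$ nearest to $y(0)$, and put $x=\lambda y$ and
$v=y-u(x)$. Then $|v|\le C_h\ell^{M+2}$ and $\|v\|_{N_1}\le C_h$. By
interpolation $|v^{(i)}|\le\ell^{M-i}$ for $i\le M$. Apply \ref{scale} to
$v$ on the two outer intervals, and let $\rho$ be the weight. Put
\[
b=\rho^{-4\kappa q}\bigl(F(y)+e-F(u(x))\bigr),\qquad
y_1=\Gamma(x,\rho^{4\kappa},b).
\]
We have $|v^{(i)}|,|e^{(i)}|\le C_h\rho^{M-i}$, hence
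$|b^{(i)}|\le C_h\rho^{1-i}$. So $y_1$ is defined. Since $\Gamma-u$ is
divisible by $s$, we obtain
\[
F(y_1)=F(y)+e,\qquad|(y_1-y)^{(i)}|\le C_h\rho^{4\kappa-i},\qquad
\dist(y_1,Z)\ge\rho^{M-1}.
\]
In particular $\|y_1-y\|_k\le\ell$.

It remains to join $y_1$ to $y$ on each of the two intervals $J^*$, where
$e=0$. In case (b) of \ref{scale} we have $b=0$ on $J^*$, and we use
$\Gamma(x,\chi\rho^{4\kappa},0)$ with a monotone smooth step $\chi$. In
case (a) we have on $J^*$
\[
|y_1-y|\le r^{3\kappa},\qquad\dist(y,Z),\ \dist(y_1,Z)\ge r^{3M},\qquad
|y^{(i)}|,\ |y_1^{(i)}|\le r^{-3i/2}\quad(i\ge1).
\]
So \ref{join} applies on a subinterval of length $r^3$, and the join is
within $\ell$ of $y$ in $C^k$. The curve which equals $y_1$ between the two
joins and $y$ outside them is the required $y+z$.

For later use we note that $y+z$ avoids $Z$ on $[-\ell,\ell]$, and that $z$
is flat wherever $y+z$ meets $Z$.
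\end{proof}

\section{Choosing global solutions smoothly}

\begin{theorem}\label{A}
For a polynomial map $F:X\to\C^p$ on a Zariski open set $X\subseteq\C^n$
and a compact interval $I$, the following conditions are equivalent:
\begin{enumerate}
\item $F_*:C^\infty(I,X)\to C^\infty(I,\C^p)$ is open.
\item $F$ is jet-flat.
\item For each $a\in\C^p$ the pair $(X,p\cdot X_a)$ is log canonical, that
is, $|F-a|^{-c}$ is locally integrable for $0<c<2p$.
\item For all $K$ and $k$ there is $N$ with the following property. If
$0<h\le\frac12$, and if $y:I\to K$ and $a$ are smooth with
$\|y\|_N\le1/h$ and $\|a-F(y)\|_N\le h^N$, then $F(\tilde y)=a$ has a
smooth solution with $\|\tilde y-y\|_k\le h^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
Conditions (2) and (3) are equivalent by \ref{prel} and \ref{mus}, and
clearly (4) implies (1).

(1) $\Rightarrow$ (2). Taking the $k$-jet at an interior point of $I$ is a
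continuous open surjection, both on $C^\infty(I,X)$ and on
$C^\infty(I,\C^p)$. So $J_kF$ is open.

(2) $\Rightarrow$ (4). By \ref{nodes} there is a thin set $Z$ for which $F$
is $\omega_Z$-stable. Choose a minimal one. By \ref{descent} it does not
meet $X$, so $\omega_Z$ is bounded below on each $K$. Thus $F$ is
$1$-stable. Now extend $y$ and $e=a-F(y)$ beyond $I$ by Seeley's extension
operator, and cut $e$ off at distance $h^L$ from $I$. If first $L$ and then
$N$ are large, \ref{stable} applies with $K'$ and $h^L$.
\end{proof}

Here is the consequence for germs. It shows that the difficulty with flat
functions met in \cite{AKLM}, 6.2, does not occur for these systems.

\begin{corollary}
Let $F$ satisfy \ref{A}, and let $a$ be any smooth germ at $0$. Then every
formal solution of $F(y)=a$ with $y(0)\in X$ is the Taylor series of a
smooth solution. For each $k$ there is $\nu$, independent of $a$, such that
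every solution modulo $t^\nu$ agrees modulo $t^k$ with a smooth solution.
\end{corollary}

\begin{proof}
By Borel's lemma there is a smooth $y$ with the given Taylor series, and
$e=a-F(y)$ is flat. Rescale $t$, cut $e$ off close to $0$, and apply
\ref{dyadic} with $\omega=1$ and $\tau=0$. The second assertion now follows
from \ref{formal}.
\end{proof}

\begin{remarks}
The proof changes $y$ only near the support of the perturbation. It gives
no useful bound for $N$, and we do not know the optimal loss of
derivatives.

The points at which the fibre of a polynomial map satisfies \ref{A}(3) form
a Zariski open set, by the semicontinuity theorem in \cite{M2}. So for the
stability of one given solution it suffices to check the condition at the
points $y(t)$. For a system $P(c(t),y)=0$ it is a condition on the
singularity of $\{P(c(t),\cdot)=0\}$ at $y(t)$, for each $t$ separately. By
\cite{El} the same applies to condition \ref{B}(3) below.
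\end{remarks}

\section{The case of rational singularities}

\begin{theorem}\label{B}
For $F$ and $I$ as in \ref{A} the following conditions are equivalent:
\begin{enumerate}
\item For every $k$ the map $F_*$ is open when both $C^\infty(I,X)$ and
$C^\infty(I,\C^p)$ carry the $C^k$-topology.
\item Every $y\in C^\infty(I,X)$ is a $C^\infty$-limit of curves $y_j$
which avoid the critical points of $F$ and satisfy $F(y_j)=F(y)$.
\item All nonempty fibres of $F$ have dimension $n-p$ and rational
singularities.
\end{enumerate}
\end{theorem}

The maps in (3) are the (FRS) morphisms of Aizenbud and Avni \cite{AA}, who
characterized them by the continuity of densities of $p$-adic image
measures.

\begin{proof}
Call a jet \emph{regular} if it is based at a regular point of $F$.
Condition (3) holds if and only if regular jets are dense in all $J_kX_a$.
This follows from \ref{mus}, since density for $k=0,1$ makes $X_a$ a local
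complete intersection which is smooth in codimension one, hence normal. By
the scaling argument in \ref{prel}, applied to the set of nonregular jets,
regular jets are then dense in all fibres of $J_kF$.

(2) $\Rightarrow$ (1). Along $y_j$ the implicit function theorem gives a
smooth $\Psi(t,b)$ with $\Psi(t,0)=y_j(t)$ and $F(\Psi(t,b))=F(y(t))+b$ for
small $b$. So the image of each $C^k$-neighbourhood of $y_j$ is a
$C^k$-neighbourhood of $F(y)$.

(1) $\Rightarrow$ (3). By \ref{A} the map $F$ is jet-flat. Suppose that a
component $W$ of $J_kX_a$ contains no regular jet. Choose $\eta\in W$ on no
other component, and a curve $y$ with jet $\eta$ at an interior point $0$
of $I$. Since $F(y)-a=O(t^{k+1})$, the curve $F(y)$ is a $C^k$-limit of
curves which equal $a$ near $0$. By (1) there are smooth $y_j\to y$ in
$C^k$, each of which lies in $X_a$ near $0$. For large $j$ the jets of
$y_j$ near $0$ lie in $W$, so $y_j$ lies in $\Sigma\cap X_a$ there.

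Stratify $\Sigma\cap X_a$ by smooth varieties $S$; by \ref{nodes} they have
dimension less than $d$. On a dense open set of times near $0$ the curve
$y_j$ lies locally in one stratum. So $\eta$ is in the closure of
$\bigcup J_kS$. Such $\eta$ are dense in $W$, hence $\dim W<(k+1)d$, which
is impossible.

(3) $\Rightarrow$ (2). Now $F$ is jet-flat and $\Sigma$ is thin. Starting
from \ref{reg}, proposition \ref{descent} gives a finite decreasing chain
of thin sets, from $\Sigma$ to a set disjoint from $X$. Let $Z\supset Z'$
be consecutive members. It suffices to approximate a curve $y$ which avoids
$Z'$, in any $C^k$, by curves with the same image under $F_*$ which avoid
$Z$. We extend $y$ a little beyond $I$, and rescale $t$ whenever \eqref{L}
requires it.

First we remove all contact of infinite order. Cover $I$ by intervals
$[(i-1)\ell,(i+1)\ell]$, with $\ell$ as small as we like, and go through
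the six rounds of \ref{loc} with $e=0$. On an interval to which
\ref{finite} applies, the contact is finite and we do nothing. On the
others we carry out the construction in \ref{descent}. By the last remark
in its proof, this removes all contact on that interval and creates no new
point of infinite contact.

Only finitely many points of contact are left in $I$. Let $m\ge1$ be their
largest order, attained say at $0$ by a polynomial $g$ vanishing on $Z$.
Carry out the construction in \ref{step} at this point, with $e=0$ and
small $\ell$. The image under $\Pi$ of the nonregular jets is an analytic
set. It is nowhere dense in each slice on which the first component of
$\Pi$ is constant. By lemma \ref{sard} below we can therefore choose
$\zeta$ such that all sheets over $v(\tau)$ are regular for all real
$\tau$. By \eqref{after} the new curve has contact of order less than $m$
on the whole interval of the construction. We do this at each point of
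order $m$, and finish by induction on $m$.
\end{proof}

\begin{lemma}\label{sard}
Let $f(t,\zeta)$ be smooth, with $t$ real and $\zeta$ in a ball of $\C^s$.
Suppose that each $f(t,\cdot)$ is holomorphic and not identically zero.
Then $f(\cdot,\zeta)$ has no zero for almost every $\zeta$.
\end{lemma}

\begin{proof}
At each zero of $f$ some derivative $\partial_\zeta^\alpha f$ vanishes and
has nonzero gradient in $\zeta$. So the zeros lie in countably many real
submanifolds of dimension $2s-1$. These project to a null set in $\C^s$.
\end{proof}

\begin{example}
Let $F=y_1^{m_1}+\dots+y_n^{m_n}$ with all $m_i\ge2$. The fibre $X_0$ is
log canonical if and only if $\sum1/m_i\ge1$, and rational if and only if
$\sum1/m_i>1$. Thus representations of a smooth complex function as a sum
of two cubes of smooth functions can be unstable. With three cubes they are
always stable, but derivatives can be lost. With four cubes nothing is
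lost.

For one equation in two unknowns, $F_*$ is open exactly when the level
curves have at most ordinary double points. For one equation in three
unknowns, no derivatives are lost exactly when the level surfaces have at
most singularities of type $A$, $D$, $E$.
\end{example}

\section{Choosing matrices with given eigenvalues smoothly}

The eigenvalues of a smooth curve of matrices need not admit a smooth
choice, and its Jordan form may change infinitely often. Nevertheless the
matrices can follow any small change of their characteristic polynomial.

\begin{result}[\cite{Ko}, \cite{He}]\label{kos}
The map which sends a complex $n\times n$ matrix to the coefficients of its
characteristic polynomial has fibres of dimension $n^2-n$ with rational
singularities. Its regular points are the matrices with a cyclic vector.
\end{result}

\begin{theorem}
Let $A(t)$, $t\in I$, be any smooth curve of complex $n\times n$ matrices.
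Let $P(t)$ be its characteristic polynomial and $C(t)$ the companion matrix
of $P(t)$.
\begin{enumerate}
\item There are smooth curves $S_j:I\to GL(n,\C)$ such that
$S_jCS_j^{-1}\to A$ in $C^\infty$.
\item For all $k$ and $\ep>0$ there is $\delta>0$ such that every smooth
curve $Q$ of monic polynomials of degree $n$ with $\|Q-P\|_k<\delta$ is the
characteristic polynomial of a smooth curve $B$ with $\|B-A\|_k<\ep$.
\end{enumerate}
\end{theorem}

By (1), every continuous invariant of smooth curves of matrices under
smooth similarity is a function of the characteristic polynomial.

\begin{proof}
Part (2) follows from \ref{kos} and \ref{B}(1). By \ref{B}(2) there are
$A_j\to A$ with characteristic polynomial $P$ such that each $A_j(t)$ has a
cyclic vector. Apply \ref{sard} to the determinant of
$S_j(t)=(\zeta,A_j(t)\zeta,\dots,A_j(t)^{n-1}\zeta)$. For a suitable
$\zeta$, depending on $j$, this matrix is invertible for all $t$, and
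$A_j=S_jCS_j^{-1}$.
\end{proof}

\begin{example}
Complex matrices are needed. The curve
$A(t)=\left(\begin{smallmatrix}0&t\\-t&0\end{smallmatrix}\right)$ on
$[-1,1]$ has characteristic polynomial $x^2+t^2$. Every nearby real curve
is triangular at some time, so its characteristic polynomial is never
$x^2+t^2+\ep$ with $\ep>0$.
\end{example}

\end{document}
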